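\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem*{definition}{Definition}

\newcommand{\vep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Isomorphism problem for vertical flows]{The isomorphism problem for vertical flows of typical Abelian differentials with one zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the measure-theoretic isomorphism class of the vertical flow of almost every Abelian differential $X$ in the stratum $\cH_g(2g-2)$, $g\geq2$. An arbitrary differential in this stratum has an isomorphic vertical flow if and only if it is, up to a reflection, a deformation of $X$ along the $g$-dimensional stable space of the Kontsevich--Zorich cocycle. In particular, the abstract flow determines the vertical measured foliation up to a reflection. We also prove that, in every stratum, a typical vertical flow is not a factor of any translation flow of smaller genus.
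\end{abstract}
\maketitle

\section{Abelian differentials and isomorphisms of vertical flows}

Fix $g\geq2$ and let $\cH_g(m_1,\ldots,m_\kappa)$ be the stratum of Abelian differentials $X=(M,\omega)$ of genus $g$ with zeros of orders $m_1,\ldots,m_\kappa$. Unless we say otherwise, differentials have area one, and ``almost every'' refers to the Masur--Veech measure. The area measure of $X$ is preserved by the vertical flow $F^X$ and by the horizontal flow $H^X$. The Teichm\"uller flow replaces $\omega$ by $e^t\re\omega+ie^{-t}\im\omega$. We denote the resulting differential by $X_t$ and identify it with $X$ as a measure space, so that
\[F^{X_t}_s=F^X_{e^ts},\qquad H^{X_t}_u=H^X_{e^{-t}u}.\]

How much of $X$ can be recovered from $F^X$, regarded as an abstract measure-preserving flow? Two operations change $X$ without changing the isomorphism class of this flow. The first is the reflection $X\mapsto X^*=(\overline M,-\overline\omega)$ in the vertical axis. The second consists in adding to $\im\omega$ a class $v$ from the stable space $E^s(X)\subset H^1(M,\R)$ of the Kontsevich--Zorich cocycle. The new differential $X^v$ has the same vertical measured foliation, and its flow is a time change of $F^X$ by a coboundary (see Lemma~\ref{stable}).

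Several non-isomorphism results are known. Fr\k{a}czek \cite{Fr} found in every stratum a dense set of differentials $X$ such that $F^X$ is not isomorphic to $F^{X_t}$ for any $t\neq0$. Chaika \cite{Ch} proved that a given ergodic transformation is disjoint from almost every interval exchange. Chaika and Hubert \cite{Ch-Hu} proved that on a typical surface the flows in almost every pair of directions are disjoint. Disjointness from the inverse flow was studied in \cite{Be-Fr-Ru}, and disjointness of rescalings of other surface flows in \cite{Be-Ka,Be-Ul}. In these results the second flow is either typical or derived from the first one in a prescribed way, so they do not describe the isomorphism class. For horocycle flows such a description is Ratner's rigidity theorem \cite{Ra}. Her method rests on shearing along the orbits, which translation flows lack. Moreover, a typical translation flow is rigid (cf.\ \cite{Ve2}). Its centralizer is therefore uncountable, and isomorphisms need not be continuous.

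We prove that for almost every $X\in\cH_g(2g-2)$ the two operations above are the only ones. That is, for \emph{every} $Y\in\cH_g(2g-2)$,
\[F^Y\text{ is isomorphic to }F^X\iff Y\text{ or }Y^*\text{ equals }X^v\text{ for some }v\in E^s(X)\]
(see Theorem~\ref{main}). No ergodic or Diophantine assumption is made on $Y$, and it suffices that $F^X$ be a factor of $F^Y$. It follows, for example, that $F^X$ is not isomorphic to the flow on $X$ in any non-vertical direction, at any speed (see Corollary~\ref{disc}). In strata with several zeros we do not determine the isomorphism class. We prove there that a typical flow cannot be realized in smaller genus, even as a factor (see Theorem~\ref{genus}).

The proof has three parts. First, by varying $\im\omega$ we show that at most scales $e^n$ no period of bounded complexity is a rigidity time (Section~\ref{secperiods}). As a result, the values of a suitable function along an orbit segment have no short periods at such scales (Section~\ref{secnames}). Second, we use these values to mark the same instants on corresponding orbits of $X_n$ and $Y_n$. Counting words, we deduce that $Y_n$ or $Y_n^*$ is close to $X_n$, and that their vertical periods differ by rigidity times (Section~\ref{seclimits}). Third, the hyperbolicity of the cocycle moves these differences through many scales, whereas rigidity times occur at few scales. This forces the differences to come from a single stable class (Section~\ref{secmain}).

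Some ingredients have earlier counterparts. Variation of the vertical periods over a fixed interval exchange is used in \cite{Av-Fo,Bu-So}. Our word count is Tijdeman's complexity bound \cite{Ti}. The continuity argument in Step~3 of Proposition~\ref{limit} is taken from \cite{Ma-Mo-Yo}. Stable deformations appear for substitution tilings in \cite{Cl-Sa}.

\section{The Kontsevich--Zorich cocycle and stable deformations}

\subsection{Return loops}
We refer to \cite{Ve1,Vi} for the facts in this subsection. Let $I$ be a horizontal segment in $X$ and let $T:I\to I$ be the first return map of $F^X$. For $j\in\Z$ let $\Gamma_j(x)\in H_1(M,\Z)$ be the class of the orbit segment from $x$ to $T^jx$, closed up along $I$. Then $\re\omega(\Gamma_j(x))=x-T^jx$, and $\im\omega(\Gamma_j(x))$ is the $j$-th return time.

Suppose that there is no vertical saddle connection. Then $F^X$ is minimal, the classes $\Gamma_1(x)$ generate $H_1(M,\Z)$, and the vertical measured foliation is determined by $T$ up to a homeomorphism. If $I$ is a suitable arbitrarily short segment of a horizontal separatrix, then $X$ is a suspension $M(\pi,\lambda,\tau)$. Here $T$ is the interval exchange with data $(\pi,\lambda)$, the return times are given by the vector $-\Omega_\pi\tau$, and $\lambda+i\tau$ are period coordinates. For $\cH_g(2g-2)$ the matrix $\Omega_\pi$ is invertible.

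\begin{definition}
A differential $(M,\omega)$ is \emph{admissible} if it has no vertical or horizontal saddle connection, its vertical flow is uniquely ergodic, and both $\re\omega$ and $\im\omega$ are injective on $H_1(M,\Z)$.
\end{definition}

Almost every differential is admissible \cite{Ma,Ve1}. If $Z$ is admissible, then a homeomorphism preserving the class of $\im\omega$ acts trivially on homology. Hence $Z$ has no non-trivial automorphism, and $Z\neq Z^*$.

\subsection{Hodge norm and Lyapunov exponents}
We denote by $\|\cdot\|_Z$ the Hodge norm on $H^1(M,\R)$ and its dual on $H_1(M,\R)$, and by $\langle\cdot,\cdot\rangle$ the intersection form. By \cite{Fo},
\begin{equation}\label{lip}
e^{-|t|}\|c\|_Z\leq\|c\|_{Z_t}\leq e^{|t|}\|c\|_Z.
\end{equation}

\begin{remark}\label{qc}
Let $Z=M(\pi,\lambda,\tau)$ and $Z'=M(\pi,\lambda,\tau')$ with $\tau'$ close to $\tau$. There is a piecewise affine map $Z\to Z'$ preserving the horizontal coordinate. As a map $Z_t\to Z'_t$ it is quasiconformal uniformly in $t\geq0$. Hence the norms $\|\cdot\|_{Z_t}$ and $\|\cdot\|_{Z'_t}$ are comparable uniformly in $t\geq0$. The same holds for $t\leq0$ if $\tau$ is fixed and $\lambda$ varies.
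\end{remark}

On each component of a stratum the Lyapunov exponents of the Hodge norm are $\pm\theta_1,\ldots,\pm\theta_g$, where $1=\theta_1>\theta_2>\ldots>\theta_g>0$ (see \cite{Fo,Av-Vi}). Let $E^s(Z)$ and $E^u(Z)$ be the stable and unstable spaces, and let $E_2(Z)$ be the Oseledets line of $\theta_2$. Put $\chi=\theta_g/2$ and $\beta=(1+\theta_2)/2<1$.

\begin{proposition}\label{kz}
There is a measurable function $C(\cdot)$ such that for almost every $Z=(M,\omega)$ the following hold.
\begin{itemize}
\item[(a)] The projections of $H^1(M,\R)=E^s(Z)\oplus E^u(Z)$ have norm at most $C(Z)$. For $t\geq0$, $c\in E^s(Z)$ and $c'\in E^u(Z)$,
\[\|c\|_{Z_t}\leq C(Z)e^{-\chi t}\|c\|_Z,\qquad\|c'\|_{Z_{-t}}\leq C(Z)e^{-\chi t}\|c'\|_Z.\]
Moreover, $\langle\re\omega,c\rangle=0$ for $c\in E^s(Z)+E_2(Z)$.
\item[(b)] If $c\in E^s(Z)$, then $c(\Gamma_j(x))$ is bounded in $j$ and $x$.
\item[(c)] If $c\in E_2(Z)$ and a closed curve $\Gamma$ consists of a vertical segment of length $\ell$ and a horizontal segment of any length, then
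\[|c(\Gamma)|\leq C(Z)(1+\ell)^\beta\|c\|_Z.\]
\item[(d)] If $0\neq c\in E_2(Z)$ and $0\neq\gamma\in H_1(M,\Z)$, then $c(\gamma)\neq0$.
\end{itemize}
\end{proposition}

\begin{proof}
Part (a) is the Oseledets theorem for a symplectic cocycle. Parts (b) and (c) follow from Zorich's deviation theorem \cite{Zo1,Zo2}. It states that, uniformly over vertical segments of length $\ell$ closed up by paths of bounded length, a stable class takes bounded values, and a class of exponent at most $\theta_2$ takes values $O((1+\ell)^{\theta_2+\vep})$. For (c) we apply it also to the horizontal flow, for which $E^u(Z)$ is the stable space.

For (d), write $Z=M(\pi,\lambda,\tau)$ and fix $\tau$. The plane $E_2(Z)+\R\im\omega$ is determined by growth rates as $t\to-\infty$, so by Remark~\ref{qc} it is locally independent of $\lambda$. Choose $c_1$ in this plane not proportional to $\im\omega$. By (a), the line $E_2(Z)$ is spanned by $\langle\re\omega,\im\omega\rangle c_1-\langle\re\omega,c_1\rangle\im\omega$. This class vanishes on $\gamma$ exactly when
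\[\langle\re\omega,\;c_1(\gamma)\im\omega-\im\omega(\gamma)c_1\rangle=0.\]
If $\im\omega(\gamma)\neq0$, this is a non-trivial linear condition on $\lambda$. Now apply Fubini's theorem.
\end{proof}

\subsection{Stable deformations}
For $Z=(M,\omega)\in\cH_g(2g-2)$ and $w\in H^1(M,\C)$, consider a path in the stratum (with no area normalization) which starts at $Z$ and along which the class of the form is $[\omega]+uw$, $0\leq u\leq1$. If such a path exists, it is unique, and we denote its endpoint by $Z+w$. For real classes $a$ and $v$,
\begin{equation}\label{transport}
(Z+a+iv)_t=Z_t+e^ta+ie^{-t}v,
\end{equation}
and one side is defined if and only if the other is.

\begin{lemma}\label{stable}
For almost every $X\in\cH_g(2g-2)$ and every $v\in E^s(X)$, the differential $X^v=X+iv$ is defined. It has area one and the same vertical measured foliation as $X$, and $F^{X^v}$ is isomorphic to $F^X$.
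\end{lemma}

\begin{proof}
By recurrence, there are arbitrarily large $t$ such that $X_t=M(\pi,\lambda,\tau)$ lies in a fixed compact piece of a period chart. Since $e^{-t}\|v\|_{X_t}\to0$, for such large $t$ we have $X_t+ie^{-t}v=M(\pi,\lambda,\tau')$ for some $\tau'$. By \eqref{transport}, $X^v$ is defined. Its area is one because $\langle\re\omega,v\rangle=0$. Both flows are special flows over the same interval exchange, and their roof functions differ by $v(\Gamma_1(x))$. By Proposition~\ref{kz}(b) this function has bounded Birkhoff sums, so it is a coboundary. Therefore the special flows are isomorphic.
\end{proof}

\section{Periods which are not rigidity times}\label{secperiods}

In this section the stratum is arbitrary. We write $U_sf=f\circ F^X_s$ and $\|\cdot\|_n=\|\cdot\|_{X_n}$, and we denote by $\bar d$ the upper density of subsets of $\N$.

\begin{proposition}\label{nonrigid}
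For almost every $X=(M,\omega)$ there is a bounded measurable function $f:M\to\R$ with the following property. For every $\eta>0$ there are a compact set $P$ of admissible differentials on which $C(\cdot)$ is bounded, and a set $G\subset\N$ with $\bar d(\N\setminus G)\leq\eta$, such that $X_n\in P$ for $n\in G$ and, for every $R>0$,
\begin{equation}\label{nc}
\liminf_{G\ni n\to\infty}\;\inf\big\{\|U_{\im\omega(\gamma)}f-f\|_{L^2}:\gamma\in H_1(M,\Z),\;0<\|\gamma\|_n\leq R\big\}>0.
\end{equation}
\end{proposition}

\begin{proof}
Let $B(R,\vep)$ be the set of $n$ for which the infimum in \eqref{nc} is less than $\vep$. It suffices to find $f$ such that
\begin{equation}\label{star}
\lim_{\vep\to0}\bar d(B(R,\vep))=0\quad\text{for every }R\in\N.
\end{equation}
Indeed, we can then choose $\vep_R$ and $N_R$ so that $\#(B(R,\vep_R)\cap[1,N])\leq\eta2^{-R-1}N$ for $N\geq N_R$. By the theorems of Lusin and Birkhoff we can choose $P$ so that $\{n:X_n\notin P\}$ has density less than $\eta/2$. We obtain $G$ by removing from $\N$ this set and all the sets $B(R,\vep_R)\cap[N_R,\infty)$.

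Property \eqref{star} is not affected by homotheties, so we drop the area normalization. By Fubini's theorem it is enough to fix a typical $X^0=M(\pi,\lambda,\tau^0)$ and to prove \eqref{star} for $X=M(\pi,\lambda,\tau)$, for almost every $\tau$ near $\tau^0$. By Remark~\ref{qc} we may replace $\|\cdot\|_n$ by $\|\cdot\|_{X^0_n}$, and we do so until the end of the proof.

The map $T$ and the classes $\Gamma_j(x)$ do not depend on $\tau$. The special flow depends only on $b=[\im\omega]\in H^1(M,\R)$, which is a surjective linear function of $\tau$. We let $b$ range over a small ball $V$ around the class $b^0$ of $X^0$, on which $\frac12\leq b(\Gamma_j(x))/b^0(\Gamma_j(x))\leq2$ for $j\neq0$.

{\bf Step 1.} For each integer $A\geq2$ choose a real Schwartz function $\psi$ whose Fourier transform has compact support in $\R\setminus\{0\}$ and equals $1$ for $1/A\leq|\xi|\leq A$. Define a bounded function on $X$ by
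\[f(F^X_sx)=\sum_{j\in\Z}\psi\big(s-b(\Gamma_j(x))\big),\qquad x\in I,\;s\in\R.\]
For each $b$, some $A$ gives $f\neq0$. Otherwise the measure $\sum_j\delta_{b(\Gamma_j(x))}$ would have Fourier transform supported at $0$, and so would be a polynomial. Hence it suffices to prove that, for fixed $A$, \eqref{star} holds for almost every $b$ with $f\neq0$. Unfolding the integral gives
\begin{equation}\label{cor}
(U_sf,f)_{L^2}=\sum_{j\in\Z}\int_I\Psi\big(s-b(\Gamma_j(x))\big)\,dx,\qquad\widehat\Psi=|\widehat\psi|^2.
\end{equation}

Fix $R$ and $0\neq c\in E_2(X^0)$. By Proposition~\ref{kz} and the theorems of Lusin and Birkhoff, there is a set $\mathcal N\subset\N$ of density as close to one as we wish, and a constant $C_0$, such that the following holds for $n\in\mathcal N$. We have $C(X^0_n)\leq C_0$, the set
\[\Lambda_n=\{\gamma\in H_1(M,\Z):0<\|\gamma\|_n\leq R\}\]
has at most $C_0$ elements, and $|c(\gamma)|\geq\|c\|_n/C_0$ for $\gamma\in\Lambda_n$. Only countably many sets $\mathcal N$ will be used.

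{\bf Step 2.} Let $n\in\mathcal N$, $\gamma\in\Lambda_n$ and $k\in\Z\setminus\{0\}$. By \eqref{lip}, $|b(\gamma)|\leq C_1e^n$ for $b\in V$. Put $s=kb(\gamma)$ in \eqref{cor}. The terms with $|b^0(\Gamma_j(x))|>4C_1|k|e^n$ contribute $O(e^{-n})$, because $\Psi$ decays rapidly. For the other terms, Proposition~\ref{kz}(c) applied to $X^0_n$ gives
\[|c(\Gamma_j(x))|\leq C_2|k|^\beta\|c\|_n,\]
with $C_2$ independent of $k$ and $n$. Since $\beta<1$, there is $k_0$, independent of $n$, such that for $|k|\geq k_0$ these terms satisfy
\begin{equation}\label{freq}
\frac{|k|}{2C_0}\|c\|_n\leq|c(k\gamma-\Gamma_j(x))|\leq2R|k|\,\|c\|_n.
\end{equation}
For an integer $K>k_0$ set
\[r_n(b)=\sum_{\gamma\in\Lambda_n}\;\sum_{k_0\leq|k|<K}\frac{K-|k|}{K^2}\,(U_{kb(\gamma)}f,f)_{L^2}.\]
These real functions are uniformly bounded on $V$. By \eqref{freq} and Fourier inversion for $\Psi$,
\[r_n(b)=\int_{H_1(M,\R)}e^{2\pi ib(\zeta)}\,dm_n(\zeta)+O(e^{-n}),\]
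where $m_n$ is a complex measure of total variation $O(e^n)$ supported on
\[\{\zeta:\;C_3^{-1}\|c\|_n\leq|c(\zeta)|\leq C_3\|c\|_n\}.\]
The constants may now depend on $K$.

{\bf Step 3.} For $n<n'$ in $\mathcal N$ we have $\|c\|_n\leq C_0e^{-\chi(n'-n)}\|c\|_{n'}$. So if $n'-n$ exceeds some constant, then $|c(\zeta+\zeta')|\geq C_4^{-1}e^{\chi n'}$ for $\zeta$ and $\zeta'$ in the supports of $m_n$ and $m_{n'}$. Let $w\geq0$ be a smooth function with compact support in $V$. Its Fourier transform decays faster than any power, so $\int r_nr_{n'}w\,db=O(e^{-n})$ for such $n$ and $n'$. Therefore
\[\int\Big(\sum_{n\in\mathcal N,\,n\leq N}r_n\Big)^2w\,db=O(N).\]
By the Borel--Cantelli lemma along the squares and the boundedness of $r_n$,
\begin{equation}\label{lln}
\frac1N\sum_{n\in\mathcal N,\,n\leq N}r_n(b)\to0\quad\text{for almost every }b\in V\text{ and every }K.
\end{equation}

Fix such a $b$ with $f\neq0$. Expanding the square gives
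\[\sum_{\gamma\in\Lambda_n}\Big\|\frac1K\sum_{k=1}^KU_{kb(\gamma)}f\Big\|_{L^2}^2\leq r_n(b)+\frac{2C_0k_0}K\|f\|_{L^2}^2.\]
If $n\in B(R,\vep)$ and $\vep\leq\|f\|_{L^2}/(2K)$, then the left side is at least $\|f\|_{L^2}^2/4$. It is non-negative for all $n$. By \eqref{lln}, $\bar d(B(R,\vep)\cap\mathcal N)\leq8C_0k_0/K$. Letting $K\to\infty$, and then letting the density of $\mathcal N$ tend to one, we get \eqref{star}.
\end{proof}

From now on $X$ is a differential for which the conclusions of Propositions~\ref{kz} and~\ref{nonrigid} hold, and $f$ is the corresponding function. Sets $G$ as in Proposition~\ref{nonrigid} will be called \emph{good}.

\section{Names of vertical orbits}\label{secnames}

Fix a sequence $n_k\to\infty$ in a good set. In this section and the next, limits in $k$ are taken along a fixed non-principal ultrafilter. The differentials $X^k=X_{n_k}$ converge to an admissible differential $Z=(M,\omega)$. We use this convergence to identify the homology groups of $X^k$ and $Z$, and to transfer compact rectangles from $Z$ to $X^k$. We denote the form of $X^k$ by $\omega_k$, and the vertical and horizontal flows of any surface under consideration by $F$ and $H$. A \emph{rectangle} is an immersed closed rectangle with horizontal and vertical sides which contains no zero.

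\begin{definition}
A bounded real sequence $(r_k)$ is \emph{rigid} if $\|f\circ F_{r_k}-f\|_{L^2(X^k)}\to0$.
\end{definition}

Rigid sequences form a group. By \eqref{nc},
\begin{equation}\label{nc2}
(\im\omega_k(\gamma))_k\text{ is not rigid if }0\neq\gamma\in H_1(M,\Z).
\end{equation}

The \emph{name} of a point $p\in X^k$ is the function $s\mapsto f(F_sp)$. For sequences $\bp=(p_k)$ and $\bp'=(p'_k)$ of points of $X^k$ and a bounded interval $S$, we write $\bp\sim_S\bp'$ if
\[\int_S|f(F_sp_k)-f(F_sp'_k)|^2\,ds\to0.\]
For $r=(r_k)$ we write $F_r\bp=(F_{r_k}p_k)$. We call $\bp$ \emph{typical} if, for every $m$,
\begin{equation}\label{typ}
\int_{-m}^m\int_{-m}^m|f(H_uF_sp_k)-f(F_sp_k)|^2\,du\,ds\to0.
\end{equation}
If $\bp$ is typical and $r$ is bounded, then $F_r\bp$ is typical. Since $H^{X^k}_u=H^X_{e^{-n_k}u}$ and $H^X$ acts continuously on $L^2$, the mean value of the integral in \eqref{typ} over $p_k\in X^k$ tends to zero. Hence there are sets $A_k\subset X^k$, of measure tending to one, such that every sequence with $p_k\in A_k$ is typical.

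\begin{lemma}\label{hor}
Let $\bp$ and $\bp'$ be typical. If $F_Sp_k$ and $F_Sp'_k$ are the vertical sides of a rectangle of bounded width, then $\bp\sim_S\bp'$.
\end{lemma}

\begin{proof}
We have $F_sp'_k=H_{a_k}F_sp_k$ for $s\in S$, with $a_k$ bounded. Compare both $f(F_sp_k)$ and $f(F_sp_k')$ with $f(H_uF_sp'_k)=f(H_{u+a_k}F_sp_k)$, integrate over $(u,s)\in[0,1]\times S$, and use \eqref{typ}.
\end{proof}

\begin{lemma}\label{spread}
There is $\rho\in(0,1/9)$ such that if $\bp$ is typical, $|r_k|\leq\rho$ and $F_r\bp\sim_{[0,1]}\bp$, then $r$ is rigid.
\end{lemma}

\begin{proof}
The horizontal flow of $Z$ is minimal and has no saddle connection. So there is $L$ such that, on all surfaces near $Z$, every horizontal segment of length $L$ crosses the middle third of every vertical segment of length one. Choose $\rho$ so that on these surfaces every saddle connection of length at most $2L+1$ has vertical component greater than $3\rho$.

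Consider a vertical segment of length $3\rho$. It cannot meet zeros both when translated by at most $L$ to the left and when translated by at most $L$ to the right, since this would produce a forbidden saddle connection. Therefore it can be translated horizontally, within a rectangle, into any given vertical segment of length one.

Let $p'_k\in A_k$ be arbitrary. Translate $F_{[-\rho,2\rho]}p'_k$ into $F_{[0,1]}p_k$. By Lemma~\ref{hor} and the assumption, $F_r\bp'\sim_{[0,\rho]}\bp'$. As $\bp'$ is arbitrary, this convergence is uniform on $A_k$. Integrating over $A_k$ and using the boundedness of $f$, we see that $r$ is rigid.
\end{proof}

\begin{lemma}\label{zero}
Every rigid sequence tends to zero.
\end{lemma}

\begin{proof}
Suppose that $r$ is rigid and $r_k\to r_\infty>0$. Take a disc $D\subset Z$ of diameter less than $\min(\rho,r_\infty)/2$, so small that $F_{[-1,2]}D$ is contained in a rectangle. By the Poincar\'e recurrence theorem there are $j\geq1$ and a smaller disc $D'\subset D$ which flows without meeting zeros for time $jr_\infty$ and lands in $D$. Closing up these orbit segments in $D$ gives a class $\gamma\in H_1(M,\Z)$ with $\im\omega(\gamma)>0$.

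Since $jr$ is rigid, we can choose a typical $\bp$, with $p_k$ in a fixed compact part of $D'$, such that $F_{jr}\bp\sim_{[0,1]}\bp$. Put $\sigma_k=jr_k-\im\omega_k(\gamma)$. Then $|\sigma_k|\leq\rho$, and the points $F_{jr_k}p_k$ and $F_{\sigma_k}p_k$ lie on the same horizontal segment of the rectangle. By Lemma~\ref{hor}, $F_\sigma\bp\sim_{[0,1]}F_{jr}\bp\sim_{[0,1]}\bp$. By Lemma~\ref{spread}, $\sigma$ is rigid. Hence $jr-\sigma=(\im\omega_k(\gamma))_k$ is rigid, contrary to \eqref{nc2}.
\end{proof}

\section{Limits of renormalized extensions}\label{seclimits}

We keep the notation of Section~\ref{secnames}. Let $Y$ be an Abelian differential of area one and of any genus, and let $\Phi:Y\to X$ be a factor map from $F^Y$ to $F^X$. Put $Y^k=Y_{n_k}$ and $f'=f\circ\Phi$. Almost every $q\in Y^k$ has the same name with respect to $f'$ as $\Phi q$ has with respect to $f$. We define typical sequences in $Y^k$ by \eqref{typ} with $f'$ in place of $f$. They fill sets of measure tending to one, and Lemma~\ref{hor} holds for them.

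\subsection{The limit surface}

\begin{lemma}\label{thick}
There are a connected closed translation surface $W$ of positive area, of genus at most that of $Y$, and a finite set $\Sigma\subset W$ containing its zeros, such that compact subsets of $W\setminus\Sigma$ embed in $Y^k$ by maps converging to local translations. If $W$ and $Y$ have the same genus, then $Y^k\to W$ in the moduli space.
\end{lemma}

\begin{proof}
Pass to the Deligne--Mumford limit of the underlying Riemann surfaces. The forms have $L^2$ norm one, so away from the nodes they converge to holomorphic forms on the components of the limit. If one of these is non-zero, we take it for $W$. If that component has the genus of $Y$, then there are no nodes.

Otherwise all the area concentrates in the annuli around the nodes. In such an annulus the form is $(a_k+\varphi_k(z)+\varphi'_k(t_k/z))\,dz/z$, where $a_k$, $\varphi_k$, $\varphi_k'$ tend to zero and $\varphi_k(0)=\varphi_k'(0)=0$. Up to $o(1)$, its area is carried by the region where $a_k$ dominates. It follows that $Y^k$ contains a flat cylinder whose area is bounded below and whose core has holonomy $(\alpha_k,\beta_k)\to0$. (If $Y$ is a torus, the same alternative is Mahler's criterion.) We show that this is impossible.

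In $Y$ the core has holonomy $(e^{-n_k}\alpha_k,e^{n_k}\beta_k)$, whose length is bounded below. Hence $|\beta_k|\geq\mathrm{const}\cdot e^{-n_k}$. Choose integers $j_k$ with $r_k=j_k|\beta_k|\to\rho/2$. The height of the cylinder tends to infinity, so for most of its points $q$ the segment $F_{[0,2]}q$ stays inside it. For these points
\[F_{r_k}F_sq=H_{u_k}F_sq\quad\text{for }s\in[0,1],\qquad\text{where }u_k=\pm j_k\alpha_k.\]
Since $e^{-n_k}u_k=O(\alpha_k)\to0$, we have $\|f'\circ H_{u_k}-f'\|_{L^2(Y^k)}\to0$. So we can choose $q_k$ in the cylinder such that $\bp=(\Phi q_k)$ is typical and $F_r\bp\sim_{[0,1]}\bp$. This contradicts Lemmas~\ref{spread} and~\ref{zero}.
\end{proof}

Let $\omega'$ be the form of $W$. Rectangles in $W$ are required to avoid $\Sigma$.

Take the area measure on a compact part of $W\setminus\Sigma$, transfer it to $Y^k$, and push it forward by $q\mapsto(q,\Phi q)$. The limit of these measures on $W\times Z$ has absolutely continuous marginals. Choosing a suitable point of its support, we obtain typical sequences $q_k\to q\in W$ and $p_k=\Phi q_k\to p\in Z$ such that the orbits of $q$ and $p$ avoid $\Sigma$ and the zeros, $q$ is recurrent, and $q_k$, $p_k$ have a common name
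\[N_k(s)=f'(F_sq_k)=f(F_sp_k).\]

\subsection{Markers}

\begin{definition}
A real number $s$ is a \emph{marker} if there are $s_k\to s$ such that
\[\int_0^1|N_k(s_k+u)-N_k(u)|^2\,du\to0.\]
\end{definition}

Of course $0$ is a marker. Lemmas~\ref{spread} and~\ref{zero} give the first of the following properties, and Lemma~\ref{hor} gives the second.
\begin{itemize}
\item[(M1)] Distinct markers are at least $\rho$ apart.
\item[(M2)] If $s$ is a marker, and $F_{[s,s+1]}p$ and $F_{[s',s'+1]}p$ are the vertical sides of a rectangle in $Z$, then $s'$ is a marker. The same holds for $q$ and $W$.
\end{itemize}

\begin{lemma}\label{section}
There is a finite union $\widehat I\subset Z$ of open horizontal segments, whose endpoints are zeros or lie on incoming vertical separatrices, such that $s$ is a marker if and only if $F_sp\in\widehat I$. If $\Sigma$ is the set of zeros of $W$ and $W$ has no vertical or horizontal saddle connection, then the same holds for $q$ and a set $\widehat J\subset W$.
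\end{lemma}

\begin{proof}
For each marker $s$, take the maximal horizontal segment through $F_sp$ all of whose points avoid the zeros during the time $[0,1]$. Let $\widehat I$ be the union of these segments. By (M2), the markers are exactly the times at which the orbit of $p$ visits $\widehat I$.

Each segment is finite by the minimality of the horizontal flow, and both its endpoints reach a zero within time one. Its length is thus the horizontal component of a saddle connection with vertical component at most one. As there is no vertical saddle connection, these lengths are bounded below. Since the orbit of $p$ is dense, (M1) shows that the flow boxes of height $\rho$ over distinct segments are disjoint. Hence there are finitely many segments. The proof for $W$ is the same.
\end{proof}

\begin{theorem}\label{genus}
Let $g\geq2$. For almost every $X$ in any stratum of genus $g$, the flow $F^X$ is not a factor of the vertical flow of any Abelian differential of genus less than $g$.
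\end{theorem}

\begin{proof}
We show that $W$ has genus at least $g$. Let $J$ be a short horizontal segment centered at $q$ which is the base of a rectangle of height one. By (M2), every time at which the orbit of $q$ visits $J$ is a marker. Hence there are times $s_1<s_2<\ldots$, tending to infinity, at which the orbit of $q$ is in $J$ and the orbit of $p$ is in one fixed segment of $\widehat I$. Closing up the two orbit segments over $[s_1,s_i]$, we obtain $\gamma_i\in H_1(M,\Z)$ and $\gamma'_i\in H_1(W,\Z)$ with
\begin{equation}\label{loops}
\im\omega(\gamma_i)=s_i-s_1=\im\omega'(\gamma'_i).
\end{equation}
By unique ergodicity, $\gamma_i/(s_i-s_1)$ converges to the asymptotic cycle $\mathcal A$ of $Z$, which is Poincar\'e dual to $\pm\re\omega$. Since $\re\omega$ is injective on $H_1(M,\Z)$, the class $\mathcal A$ lies in no proper rational subspace. So the $\gamma_i$ span $H_1(M,\Q)$. By \eqref{loops} and the injectivity of $\im\omega$, the periods of $\im\omega'$ span a space of dimension at least $2g$ over $\Q$. Thus the genus of $W$, and hence that of $Y$, is at least $g$.
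\end{proof}

\subsection{Identification of the limit}

\begin{proposition}\label{limit}
Suppose that $X,Y\in\cH_g(2g-2)$. After replacing $Y$ by $Y^*$ if necessary, we have $Y^k\to Z$. If $\omega'_k$ is the form of $Y^k$, then for every $\gamma\in H_1(M,\Z)$ the sequence $(\im\omega'_k(\gamma)-\im\omega_k(\gamma))_k$ is rigid.
\end{proposition}

\begin{proof}
We first find segments in $Z$ and $W$ which the orbits of $p$ and $q$ visit simultaneously, and then show that the two return maps coincide.

{\bf Step 1.} By the proof of Theorem~\ref{genus}, $W$ has genus $g$. So $Y^k\to W\in\cH_g(2g-2)$, and we take for $\Sigma$ the zero of $W$. The same proof shows that $\im\omega'$ is injective on $H_1(W,\Z)$, and that there is a unique isomorphism $\iota:H_1(W,\Q)\to H_1(M,\Q)$ with $\im\omega\circ\iota=\im\omega'$. In the notation of \eqref{loops}, $\iota\gamma_i'=\gamma_i$.

Every saddle connection $\alpha$ of $W$ is a closed curve, and it is non-zero in homology because its holonomy is non-zero. It cannot be horizontal, since $\im\omega'$ is injective. If it were vertical, the orbit of $q$ would not cross it, so the intersection numbers $\langle\alpha,\gamma'_i\rangle$ would be bounded. This would give $\langle\alpha,\iota^{-1}\mathcal A\rangle=0$, although $\mathcal A$ lies in no rational hyperplane. So $W$ has no vertical or horizontal saddle connection, and Lemma~\ref{section} provides $\widehat J$.

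{\bf Step 2.} The gaps between consecutive markers are the return times to $\widehat I$ along the orbit of $p$, and also the return times to $\widehat J$ along the orbit of $q$. They form a sequence over a finite alphabet. Let $P(m)$ be the number of its subwords of length $m$.

Cut $\widehat I$ at the points which meet the zero or an endpoint of $\widehat I$ no later than their $m$-th return. On each resulting interval the first $m$ return times are constant. There are $2g-1$ incoming separatrices, and each cut point is among the last $m+O(1)$ intersections of one of them with $\widehat I$. So there are at most $(2g-1)m+O(1)$ intervals. The same holds for $\widehat J$.

Now consider the connected graph whose vertices are the subwords of length $m$ and whose edges are the subwords of length $m+1$, each edge joining its prefix to its suffix. Its cycle space has rank $P(m+1)-P(m)+1$. Give each edge the weight equal to its first letter. Successive returns of the orbit of $p$ to one of our intervals produce cycles. Their weights are the values of $\im\omega$ on the return loops, so they span a space of dimension $2g$ over $\Q$. Hence $P(m+1)-P(m)\geq2g-1$, and
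\[P(m)\geq(2g-1)(m-1).\]

Every subword of length $m$ is carried by at least one interval in $\widehat I$ and at least one in $\widehat J$. Comparing the counts, we see that all but $O(1)$ of them are carried by exactly one interval in each. Take $m>3/\rho$ so large that such a word exists, and let $I\subset Z$ and $J\subset W$ be its open intervals. Then
\begin{equation}\label{sync}
F_sp\in I\iff F_sq\in J,
\end{equation}
and the points of $I$ and $J$ avoid the zeros during the time $[0,3]$.

From now on $s_1<s_2<\ldots$ are all the positive times in \eqref{sync}. Put $x_i=F_{s_i}p$ and $x'_i=F_{s_i}q$, and let $\gamma_i$, $\gamma_i'$ be the loops over $[s_1,s_i]$. They generate the integer homology groups, and $\iota\gamma_i'=\gamma_i$ by \eqref{loops}.

{\bf Step 3.} Let $T$ be the return map to $I$, and put $\varphi(x)=-\re\omega'(\iota^{-1}\Gamma_1(x))$. The Birkhoff sums of $\varphi$ along the orbit of $x_1$ are $x_i'-x'_1$, so they are bounded. Doubling the orbits of the discontinuities turns $T$ into a minimal homeomorphism of a Cantor set on which $\varphi$ is continuous. The Gottschalk--Hedlund theorem gives a function $h$ on $\overline I$, with one-sided limits everywhere, such that $h\circ T-h=\varphi$ and $h(x_i)=x'_i$.

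If a regular orbit segment joins $x,y\in I$, then $h(y+u)-h(x+u)$ is constant for small $u$. So $h$ has the same jump at $x$ and at $y$. Since there is no saddle connection, every $x\in I$ has an infinite regular half-orbit, and this half-orbit meets $I$ in infinitely many points. But $h$ has only finitely many jumps exceeding any given size. Therefore $h$ is continuous.

By symmetry, $x_i'\mapsto x_i$ also extends continuously. Hence $h:\overline I\to\overline J$ is a homeomorphism. It conjugates the two return maps and preserves the return times. Since $\varphi$ is piecewise constant, the measure $|dh|$ is $T$-invariant, and unique ergodicity shows that $h$ is affine. Both surfaces have area one and the same return times, so $|I|=|J|$. After replacing $Y$ by $Y^*$ if necessary, $h$ is a translation.

It follows that there is a homeomorphism $W\to Z$ which induces $\iota$ and identifies the vertical measured foliations. Using short segments of corresponding horizontal separatrices, we can write $Z=M(\pi,\lambda,\tau)$ and $W=M(\pi,\lambda,\tau')$. The equality $\im\omega\circ\iota=\im\omega'$ means that $\Omega_\pi\tau=\Omega_\pi\tau'$. So $\tau=\tau'$ and $W=Z$, with homology identified by $\iota$.

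{\bf Step 4.} Transfer $I$ and $J$ to horizontal segments of $X^k$ and $Y^k$. The orbits of $p_k$ and $q_k$ cross them at times $t_i^k\to s_i$ and $t_i^k+\vep_i^k\to s_i$ respectively, and
\[\im\omega'_k(\gamma_i)-\im\omega_k(\gamma_i)=\vep_i^k-\vep_1^k.\]
Apply Lemma~\ref{hor} first in $X^k$ and then in $Y^k$. Up to errors tending to zero in $L^2([1,2],du)$, we obtain
\[N_k(t_1^k+\vep_i^k+u)\approx N_k(t_i^k+\vep_i^k+u)\approx N_k(t_1^k+\vep_1^k+u).\]
By Lemma~\ref{spread}, $(\vep_i^k-\vep_1^k)_k$ is rigid. Since the $\gamma_i$ generate $H_1(M,\Z)$, the proof is complete.
\end{proof}

The sequence $(n_k)$ and the ultrafilter were arbitrary. Hence Proposition~\ref{limit} can be restated as follows.

\begin{corollary}\label{close}
Let $X,Y\in\cH_g(2g-2)$, let $F^X$ be a factor of $F^Y$, and let $G$ be good. For all large $n\in G$ there are $Y^{(n)}\in\{Y,Y^*\}$ and $a_n,v_n\in H^1(M,\R)$ such that $Y^{(n)}=X+a_n+iv_n$ and, as $n\to\infty$ in $G$,
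\begin{gather}
e^n\|a_n\|_n\to0,\qquad e^{-n}\|v_n\|_n\to0,\label{small}\\
\max\big\{\|U_{v_n(\gamma)}f-f\|_{L^2}:\gamma\in H_1(M,\Z),\;\|\gamma\|_n\leq R\big\}\to0\quad\text{for every }R.\label{vrigid}
\end{gather}
\end{corollary}

\section{The isomorphism class of a typical vertical flow}\label{secmain}

\begin{theorem}\label{main}
Let $g\geq2$. For almost every $X\in\cH_g(2g-2)$ and every $Y\in\cH_g(2g-2)$, both of area one, the following conditions are equivalent:
\begin{itemize}
\item[(i)] $F^X$ and $F^Y$ are isomorphic as measure-preserving flows;
\item[(ii)] $F^X$ is a factor of $F^Y$;
\item[(iii)] $Y=X^v$ or $Y^*=X^v$ for some $v\in E^s(X)$.
\end{itemize}
\end{theorem}

\begin{proof}
By Lemma~\ref{stable}, (iii) implies (i), and clearly (i) implies (ii). Assume (ii). Take a good set $G$ with $\bar d(\N\setminus G)\leq1/100$, let $P$ be its compact set, and let $(Y^{(n)},a_n,v_n)$ be given by Corollary~\ref{close}. We will show that this triple is eventually constant.

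{\bf Step 1.} Admissible differentials have no automorphisms and differ from their reflections. So there is $\vep_0\in(0,1)$ such that, for each $Z\in P$, the differentials $Z+a+iv$ with $\|a\|_Z,\|v\|_Z\leq\vep_0$ are defined, and they and their reflections are pairwise distinct. By \eqref{lip}, $e^t\|a\|_t$ is non-decreasing in $t$. Together with \eqref{transport} and \eqref{small}, this shows that for all large $t\leq n$ in $G$,
\begin{equation}\label{back}
e^{-t}\|v_n\|_t\leq\vep_0\quad\Longrightarrow\quad(Y^{(t)},a_t,v_t)=(Y^{(n)},a_n,v_n).
\end{equation}

{\bf Step 2.} For $0\neq v\in H^1(M,\R)$ put $j(v,t)=\lfloor\log\|v\|_t\rfloor$. We claim that there is a constant $D$ such that, for every $v$,
\begin{equation}\label{sweep}
\text{the map }G\ni t\mapsto j(v,t)\text{ is at most }D\text{-to-one.}
\end{equation}
Indeed, suppose that $t_1<t<t_2$ in $G$ give the same value. Estimate the stable component of $v$ at time $t$ from time $t_1$, and the unstable component from time $t_2$. By Proposition~\ref{kz}(a),
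\[1\leq e\,\sup_PC(\cdot)^2\,\big(e^{-\chi(t-t_1)}+e^{-\chi(t_2-t)}\big).\]
So $t$ is within a bounded distance of $t_1$ or $t_2$, which proves \eqref{sweep}.

Put $\delta=1/(7D)$ and take a second good set $G'$ with $\bar d(\N\setminus G')\leq\delta/100$. We claim that there is $t_0$ such that
\begin{equation}\label{scale}
t\in G,\quad t\geq t_0,\quad v_t\neq0,\quad j(v_t,t)\geq t_0\quad\Longrightarrow\quad j(v_t,t)\notin G'.
\end{equation}
Since $P$ is compact, there is $R$ such that for each large $t\in G$ some $\gamma\in H_1(M,\Z)$ satisfies $\|\gamma\|_t\leq R$ and $\|v_t\|_t/R\leq|v_t(\gamma)|\leq R\|v_t\|_t$. If \eqref{scale} failed for every $t_0$, then \eqref{vrigid} would give $j_k\to\infty$ in $G'$ and numbers $s_k$ with $1/R\leq e^{-j_k}s_k\leq eR$ and $\|U_{s_k}f-f\|_{L^2}\to0$. This contradicts Lemma~\ref{zero} for the surfaces $X_{j_k}$.

{\bf Step 3.} Call $n\in\N$ \emph{regular} if in every interval of integers $[n-L,n]$, $0\leq L<n$, the proportion of $\N\setminus G$ is at most $1/2$ and the proportion of $\N\setminus G'$ is at most $\delta$. Regular numbers belong to $G$. By the one-sided maximal inequality, the non-regular numbers have upper density at most $3/100$. We claim that for all large regular $n$,
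\begin{equation}\label{long}
e^{-t}\|v_n\|_t\leq\vep_0\quad\text{for all integers }t\in[4n/5,n].
\end{equation}

Suppose not. Then there is $L\leq n/5$ such that the inequality holds on $[n-L,n]$ and fails at $n-L-1$. By \eqref{lip},
\[\vep_0<e^{2(L+1)}e^{-n}\|v_n\|_n,\]
so \eqref{small} shows that $L$ is large when $n$ is large. Let $t\in G\cap[n-L,n]$. By \eqref{back}, $v_t=v_n$. Using \eqref{lip} again, we get
\[n-3L\leq n-2L-2+\log\vep_0\leq\log\|v_n\|_t\leq n.\]
Since $n-3L\geq2n/5$, it follows from \eqref{scale} that $j(v_n,t)\in[n-3L,n]\setminus G'$. There are at least $(L+1)/2$ such $t$. By \eqref{sweep} and the regularity of $n$,
\[\frac{L+1}{2D}\leq\#\big([n-3L,n]\setminus G'\big)\leq\frac{3L+1}{7D},\]
which is false. This proves \eqref{long}.

{\bf Step 4.} For every large $t$ there is a regular $n$ with $4n/5\leq t<n$. By \eqref{back} and \eqref{long}, any two large consecutive elements of $G$ have the same triple. So there are $a$, $v$ and $Y'\in\{Y,Y^*\}$ such that $(Y^{(t)},a_t,v_t)=(Y',a,v)$ for all large $t\in G$. The function $e^t\|a\|_t$ is non-decreasing and tends to zero along $G$. Hence $a=0$ and $Y'=X+iv$.

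Suppose that $v\notin E^s(X)$. Then $\|v\|_t\to\infty$, while $j(v,t)\leq t+O(1)$ by \eqref{lip}. By \eqref{scale} and \eqref{sweep}, for large $N$ the set $[1,N+O(1)]\setminus G'$ has at least $N/(2D)$ elements. This contradicts $\bar d(\N\setminus G')\leq\delta/100$. Therefore $v\in E^s(X)$, and (iii) holds.
\end{proof}

\section{Direction flows and orbits of the Teichm\"uller flow}

The group $SL(2,\R)$ acts on differentials through its linear action on the column $(\re\omega,\im\omega)$. The vertical flows of the differentials $BX$, $B\in SL(2,\R)$, are the flows on $X$ in all directions and at all speeds. In the stratum $\cH_g(2g-2)$, the following result extends the non-isomorphism theorem of \cite{Fr} from a dense set to a set of full measure. It also extends the non-isomorphism result of \cite{Ch-Hu} from almost all directions to all non-vertical ones.

\begin{corollary}\label{disc}
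Let $g\geq2$. For almost every $X\in\cH_g(2g-2)$ and every $B\in SL(2,\R)$, if $F^{BX}$ is isomorphic to $F^X$, then the first row of $B$ is $(\pm1,0)$. In particular, $F^{X_t}$ is not isomorphic to $F^X$ for any $t\neq0$, and no flow on $X$ in a non-vertical direction is isomorphic to $F^X$.
\end{corollary}

\begin{proof}
Let $(b_1,b_2)$ be the first row of $B$. By Theorem~\ref{main}, there is an automorphism $A$ of the group $H_1(M,\Z)$ such that
\[b_1\re\omega+b_2\im\omega=\pm\re\omega\circ A.\]
Fix $A\neq\pm\mathrm{Id}$. Since $2g>2$, the classes $\re\omega$, $\im\omega$ and $\re\omega\circ A$ are linearly independent for almost every $X$. There are only countably many $A$. So for almost every $X$ we must have $A=\pm\mathrm{Id}$, and hence $(b_1,b_2)=(\pm1,0)$.
\end{proof}

\end{document}
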